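\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\forc}{\Vdash}
\newcommand{\ran}{{\rm Ran}}
\newcommand{\col}{{\rm Col}}
\newcommand{\ns}{{\rm NS}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\alp}{{\alpha}}
\newcommand{\lam}{{\lambda}}
\newcommand{\oo}{{\omega}}
\newcommand{\pb}{\setminus}
\newcommand{\BB}{{\mathcal B}}

\title{A metric space with only Borel subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Laczkovich asked whether a Hausdorff space without isolated points can be
non-meager although all of its subsets are Borel. The question comes from the
real line. Martin's axiom with the negation of CH gives uncountable sets of
reals with only Borel subsets, but by a theorem of Luzin \cite{luzin} no
separable metric space can be an example. Shelah \cite{shelah} proved that a
positive answer is equiconsistent with a measurable cardinal. Ivanyos and
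Sz\'ekely \cite{is} recently modified his space so that all subsets are
$G_\delta$, and the closely related Baire irresolvable spaces go back to
Kunen, Szyma\'nski and Tall \cite{kst}. None of these spaces is metrizable.
Frankiewicz and Kunen \cite{fk} obtained from a measurable cardinal a Baire
metric space with a partition into meager sets all of whose subunions have the
Baire property. For Laczkovich's question the pieces would have to be single
points.

We show that the example can be metric, and that this takes the problem from
measurable cardinals to determinacy. A metric example of size $\aleph_1$ has
exactly the consistency strength of infinitely many Woodin cardinals, that is,
of AD. A metric example of any size together with CH has exactly the strength
of ${\rm AD}_{\mathbb R}$ with $\Theta$ regular. One case of the lower bound,
for large spaces when CH fails, remains open and is described at the end.

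A set is {\sl $\sigma$-discrete} if it is a countable union of discrete
subspaces. Two sets {\sl differ by} their symmetric difference.

\bigskip
\noindent{\bf Theorem 1.}
{\sl Over {\rm ZFC}, these four statements have the same consistency strength.}
\begin{enumerate}
\item {\sl There are infinitely many Woodin cardinals.}
\item {\sl Some non-meager $T_1$ space of weight at most $\aleph_1$, without
isolated points, has only subsets with the Baire property.}
\item {\sl In some non-meager metric space of cardinality $\aleph_1$, without
isolated points, each subset is the union of a $G_\delta$ and an $F_\sigma$.}
\item {\sl In some metric space which is not $\sigma$-discrete, each subset
differs from an open set by a $\sigma$-discrete set.}
\end{enumerate}
{\sl Moreover, $(4)$ is equivalent in {\rm ZFC} to}
\begin{itemize}
\item[$(*)$] {\sl the nonstationary ideal restricted to some stationary
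$S\subseteq\oo_1$ is $\aleph_1$-dense.}
\end{itemize}

\bigskip
\noindent{\bf Theorem 2.}
{\sl These three theories have the same consistency strength.}
\begin{enumerate}
\item {\sl ${\rm ZF}+{\rm AD}_{\mathbb R}+{}$``$\Theta$ is regular''.}
\item {\sl ${\rm ZFC}+{\rm CH}+{}$``some non-meager metric space without
isolated points has only subsets with the Baire property''.}
\item {\sl ${\rm ZFC}+{\rm CH}+{}$``some non-meager metric space without
isolated points has only Borel subsets''.}
\end{enumerate}

\bigskip
In Theorem 1(3) one cannot ask that all subsets be $G_\delta$, or equivalently
$F_\sigma$. A metric space without isolated points has a dense
$\sigma$-discrete subset. This subset is meager, and if it is $G_\delta$ then
its complement is meager too.

Ideals on $\oo_1$ are assumed to be proper and to contain the countable sets.
An ideal $I$ is {\sl $\aleph_1$-dense} if there are $\aleph_1$ sets outside
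$I$ such that each set outside $I$ includes one of them mod $I$. We write
$\ns$ for the nonstationary ideal on $\oo_1$. Large cardinals and determinacy
enter only through the following two known theorems.

\begin{itemize}
\item[(A)] (Woodin \cite[Corollary 6.150]{woodin}; see also the introduction
of \cite{lietz}.) Over ZFC, the following have the same consistency strength:
there are infinitely many Woodin cardinals; $\ns$ is $\aleph_1$-dense; there
is a normal $\aleph_1$-dense ideal on $\oo_1$.
\item[(B)] (Adolf, Sargsyan, Trang, Wilson and Zeman
\cite[Theorem 1.5, Corollary 1.6]{astwz}; the upper bounds are due to Woodin.)
The following have the same consistency strength:
${\rm ZF}+{\rm AD}_{\mathbb R}+{}$``$\Theta$ is regular'';
${\rm ZFC}+{\rm CH}+{}$``there is a normal $\aleph_1$-dense ideal on
$\oo_1$''; ${\rm ZFC}+{\rm CH}+{}$``each stationary subset of $\oo_1$ has a
stationary subset $S$ such that $\ns$ restricted to $S$ is
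$\aleph_1$-dense''.
\end{itemize}

\bigskip
\noindent{\bf Proof of Theorem 1.}
We begin by building a space from $(*)$. The construction combines the spaces
of sequences of countable ordinals studied by Stone \cite{stone} and Pol
\cite{pol} with Woodin's device of coding a dense ideal by enumerations of
countable ordinals \cite[Chapter 6]{woodin}.

Let $S$ be as in $(*)$; we may assume that it consists of infinite ordinals.
Fix stationary sets $D_\xi\subseteq S$ $(\xi<\oo_1)$ such that for each
stationary $A\subseteq S$ some $D_\xi\pb A$ is nonstationary. For $\alp\in S$
choose a bijection $e_\alp:\oo\to\alp$, and define
$x_\alp:\oo\to\oo_1\times2$ by
\[
 x_\alp(n)=\begin{cases}
 (e_\alp(n),1)&\text{if }\alp\in D_{e_\alp(n)},\\
 (e_\alp(n),0)&\text{otherwise.}
 \end{cases}
\]
These sequences are distinct. For a finite sequence $s$ put
$B_s=\{\alp\in S:s\subseteq x_\alp\}$. Countable completeness of $\ns$ and
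finitely many applications of Fodor's lemma give the following.
\begin{itemize}
\item[$(\dagger)$] If a finite initial segment of $x_\alp$ is chosen for each
$\alp$ in a stationary subset of $S$, then the same segment is chosen
stationarily often.
\end{itemize}
In particular the union of all nonstationary $B_s$ is nonstationary. Let $X$
be what remains of $S$ when this union is removed. For distinct
$\alp,\beta\in X$ let $d(\alp,\beta)=2^{-n}$, where $n$ is least with
$x_\alp(n)\ne x_\beta(n)$. This is a metric, and the sets $X\cap B_s$ form a
base.

\bigskip
\noindent{\bf Claim 1.}
{\sl In the space $X$:}
\begin{enumerate}
\item {\sl Nonempty open sets are stationary.}
\item {\sl A nonstationary set is a countable union of closed discrete sets.}
\item {\sl Each set differs from an open set by a nonstationary set.}
\item {\sl The meager sets are exactly the nonstationary sets.}
\item {\sl Each set is the union of a $G_\delta$ and an $F_\sigma$.}
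\end{enumerate}

\bigskip
\noindent{\bf Proof.}
1. If $B_s$ meets $X$ then $B_s$ is stationary, and $S\pb X$ is not.

2. Let $A\subseteq X$ be disjoint from a club $C$, with $0\in C$. For
$\alp\in A$ the ordinal $\gamma(\alp)=\max(C\cap\alp)$ exists. The fibers of
$\gamma$ are bounded, so there is a function $k:A\to\oo$ which is one-to-one
on each of them. Now $A$ is the union of the sets
\[
 A_{n,m}=\{\alp\in A: e_\alp(n)=\gamma(\alp),\ k(\alp)=m\}\qquad(n,m<\oo).
\]
If $\alp\ne\beta$ are in $A_{n,m}$ then $\gamma(\alp)\ne\gamma(\beta)$. So
$x_\alp(n)\ne x_\beta(n)$ and $d(\alp,\beta)\ge2^{-n}$. Hence $A_{n,m}$ is
closed and discrete.

3. Given $A\subseteq X$, let $U$ be the union of all open sets $O$ such that
$O\pb A$ is nonstationary. By $(\dagger)$, $U\pb A$ is nonstationary. Suppose
that $A\pb U$ is stationary, and take $\xi$ such that $D_\xi\pb(A\pb U)$ is
nonstationary. The set
\[
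 O=\{\alp\in X: x_\alp(n)=(\xi,1)\text{ for some }n\}
  =(X\cap D_\xi)\pb(\xi+1)
\]
is open and stationary. As $O\pb A$ is nonstationary, $O\subseteq U$. But then
$O\subseteq D_\xi\pb(A\pb U)$, a contradiction.

4. By part 1 there are no isolated points, so closed discrete sets are nowhere
dense. By part 2, nonstationary sets are therefore meager. Conversely, let $F$
be nowhere dense, and let the open set $U$ differ from $F$ by a nonstationary
set. Then $U\pb\overline F$ is open and nonstationary, hence empty. So $U$ is
empty and $F$ is nonstationary. It follows that all meager sets are
nonstationary.

5. By part 3 we can write $A=(U\pb N)\cup N'$ with $U$ open and $N,N'$
nonstationary. By part 2, $N$ and $N'$ are $F_\sigma$.

\medskip
So $(*)$ implies both (3) and (4). Clearly (3) implies (2). Our next aim is to
get a normal $\aleph_1$-dense ideal from (2).

Call a space {\sl good} if it is a nonempty $T_1$ space without isolated
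points, none of its nonempty open sets is meager, and all of its subsets have
the Baire property. We shall use two ways of obtaining good spaces.
\begin{itemize}
\item[(G1)] Let $X$ be a non-meager $T_1$ space without isolated points, all
of whose subsets have the Baire property. By the Banach category theorem the
union of its meager open sets is meager, and so is the closure of this union.
The complement of that closure is good.
\item[(G2)] Let $X$ be good and let $A\subseteq X$ be non-meager. There is a
nonempty open $O$ such that $O\pb A$ is meager. Since $Y=A\cap O$ is dense in
$O$, a subset of $Y$ is meager in $Y$ if and only if it is meager in $X$. It
follows that $Y$ is good.
\end{itemize}
Bases are assumed not to contain the empty set. The next claim is a
Kuratowski--Ulam argument, and its case $\lam=\aleph_0$ gives the theorem of
Luzin mentioned above.

\bigskip
\noindent{\bf Claim 2.}
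{\sl If $\lam$ is infinite and $X$ is a good space of weight at most $\lam$,
then some union of $\lam$ meager subsets of $X$ is non-meager. In particular,
good spaces have uncountable weight.}

\bigskip
\noindent{\bf Proof.}
Suppose that all unions of $\lam$ meager sets are meager. Applying (G2) to a
non-meager set of least cardinality, we may assume that $X$ has a well-ordering
in which all the sets $\{y:y\le x\}$ are meager. Cover $\{y:y\le x\}$ by
nowhere dense sets $F_{x,n}$ $(n<\oo)$. Let $\BB$ be a base of size at most
$\lam$. For $n<\oo$ and $B,W\in\BB$ put
\begin{align*}
 A(n,B)&=\{x\in X:B\cap F_{x,n}=\emptyset\},\\
 O(n,W)&=\bigcup\{B\in\BB: A(n,B)\cap W\text{ is non-meager}\}.
\end{align*}
The open set $O(n,W)$ is dense. Indeed, if $O$ is nonempty and open, then $W$
is covered by the sets $A(n,B)$ with $B\subseteq O$. There are at most $\lam$
of them, so one meets $W$ in a non-meager set.

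By our assumption, some point $y$ belongs to all the sets $O(n,W)$. For each
$n$, the set $\{x:y\notin F_{x,n}\}$ then meets every $W\in\BB$ in a
non-meager set. It has the Baire property, so it is comeager. The intersection
of these countably many sets is included in the meager set $\{x:x<y\}$. So $X$
is meager, a contradiction.

\medskip
It was observed in \cite{shelah} that in this situation the meager ideal is
precipitous. We need the following form of that observation.

\bigskip
\noindent{\bf Claim 3.}
{\sl Let $\BB$ be a base of the good space $X$, and let $G$ be generic over
$V$ for $(\BB,\subseteq)$. Then
\[
 {\mathcal U}=\{A\in P(X)^V: B\pb A\text{ is meager in $V$ for some }B\in G\}
\]
is an ultrafilter on $P(X)^V$, and the ultrapower of $V$ by ${\mathcal U}$ is
well-founded. If $j:V\to M$ is the resulting embedding into a transitive
class, then $M$ is closed under $\oo$-sequences from $V[G]$.}

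\bigskip
\noindent{\bf Proof.}
No member of $\BB$ is meager, so ${\mathcal U}$ is a proper filter. Given
$A\subseteq X$ and $B\in\BB$, the Baire property yields $B'\subseteq B$ in
$\BB$ such that $B'\pb A$ or $B'\cap A$ is meager. By genericity,
${\mathcal U}$ is an ultrafilter. Also, if $B$ forces $A\in{\mathcal U}$ then
$B\pb A$ is meager, since otherwise $B'\cap A$ is meager for some
$B'\subseteq B$ in $\BB$.

Let $\dot f$ be a name for a function on $X$ belonging to $V$. Take a maximal
antichain of conditions deciding $\dot f$. Its members are pairwise disjoint,
so the decided functions can be pieced together into a single $f\in V$, which
is forced to equal $\dot f$ mod ${\mathcal U}$. Consequently every
$\oo$-sequence in $V[G]$ of elements of the ultrapower has the form
$\langle[f_n]:n<\oo\rangle$ with $\langle f_n:n<\oo\rangle\in V$.

If some $B$ forced such a sequence to be $\in$-decreasing, then all $x\in B$
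outside a meager set would satisfy $f_{n+1}(x)\in f_n(x)$ for every $n$. This
is impossible, so the ultrapower is well-founded. Finally, the function
$x\mapsto\langle f_n(x):n<\oo\rangle$ represents the given sequence in $M$.

\medskip
The argument for the next claim is essentially Taylor's \cite{taylor}.

\bigskip
\noindent{\bf Claim 4.}
{\sl Suppose that a forcing $Q$ of size at most $\aleph_1$ adds an elementary
embedding $j$ of $V$ into a transitive class, with $j(\oo_1^V)>\oo_1^V$. Then
there is a normal $\aleph_1$-dense ideal on $\oo_1$.}

\bigskip
\noindent{\bf Proof.}
The embedding fixes the ordinals which are countable in $V$. So the ultrafilter
$D=\{A\in P(\oo_1)^V:\oo_1^V\in j(A)\}$ contains no bounded set, and it is
closed under diagonal intersections of sequences from $V$. All we use is a
name $\dot D$ for such an ultrafilter. For $q\in Q$ let
$I_q=\{A\subseteq\oo_1:q\forc A\notin\dot D\}$. These are normal ideals, and
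so is $I=\bigcap_qI_q$.

Let ${\mathcal A}_q$ be a maximal family of members of $I_q\pb I$ whose
pairwise intersections are in $I$. Each member is forced into $\dot D$ by some
condition, and no condition does this for two members. So
$|{\mathcal A}_q|\le\aleph_1$. Let $E_q$ be the complement of a diagonal union
of ${\mathcal A}_q$. The diagonal union is in $I_q$, so $E_q\notin I$. Since
$E_q$ has countable intersection with each member of ${\mathcal A}_q$,
maximality gives $B\cap E_q\in I$ for all $B\in I_q$.

Now if $A\notin I$, then some $q$ forces $A\in\dot D$. So
$\oo_1\pb A\in I_q$, and therefore $E_q\pb A\in I$. Thus the sets $E_q$
witness that $I$ is $\aleph_1$-dense.

\medskip
Assume (2). By (G1), Claim 2 and (G2), there is a good space $X$ of weight
$\aleph_1$ which is the union of meager sets $A_\xi$ $(\xi<\oo_1)$. Let $f(x)$
be the least $\xi$ with $x\in A_\xi$. Force with a base of size $\aleph_1$, and
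let $j$ be as in Claim 3. For $\xi<\oo_1^V$ the set $\{x:f(x)\le\xi\}$ is
meager, so $\xi\le j(\xi)<[f]<j(\oo_1^V)$. Hence $j(\oo_1^V)>\oo_1^V$, and
Claim 4 gives a normal $\aleph_1$-dense ideal on $\oo_1$.

By (A), it follows that (1), (2), (3) and $(*)$ have the same consistency
strength. It remains to derive $(*)$ from (4), where nothing is assumed about
the size of the space. We give ${}^\oo\lam$ the product of the discrete
topologies. Its basic open sets are $[s]=\{y:s\subseteq y\}$ for
$s\in{}^{<\oo}\lam$.

\bigskip
\noindent{\bf Claim 5.}
{\sl A good metric space has a good subspace which is homeomorphic to a dense
subspace $Y$ of ${}^\oo\lam$, for some uncountable $\lam$. For any function
$h:{}^{<\oo}\lam\to\lam$, all $y\in Y$ outside a meager subset of $Y$ satisfy}
\[
 h(y\rest n)\in\ran(y)\quad\text{\sl for every }n<\oo. \tag{$\ddagger$}
\]

\bigskip
\noindent{\bf Proof.}
Let $U_\emptyset$ be a nonempty open set of the least possible weight $\lam$.
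By Claim 2, $\lam$ is uncountable.

Each nonempty open $O\subseteq U_\emptyset$ has $\lam$ disjoint nonempty open
subsets. To see this, take a maximal $2^{-k}$-separated set $T_k\subseteq O$
for each $k$. Their union is dense in $O$, so $\sup_k|T_k|=\lam$, and $O$ has
$|T_k|$ disjoint nonempty open subsets. This suffices if ${\rm cf}(\lam)>\oo$.
If ${\rm cf}(\lam)=\oo$, apply it inside each of infinitely many disjoint
nonempty open subsets of $O$.

We can therefore choose open sets $U_s$ $(s\in{}^{<\oo}\lam)$ so that the sets
$U_{s^\frown\xi}$ $(\xi<\lam)$ list, without repetition, a maximal disjoint
family of nonempty open subsets of $U_s$ of diameter at most $2^{-|s|}$. The
set $Y=\bigcap_n\bigcup_{|s|=n}U_s$ is comeager in $U_\emptyset$, so it is good
as in (G2). The sets $Y\cap U_s$ are nonempty and form a base of $Y$. Hence the
map sending each point of $Y$ to its branch is a homeomorphism onto a dense
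subset of ${}^\oo\lam$.

For the last assertion, each set $\{y:h(y\rest n)\in\ran(y)\}$ is open and
dense in ${}^\oo\lam$, so its trace on $Y$ is open and dense in $Y$.

\medskip
Let $X$ be as in (4). A metric space has a base which is a countable union of
disjoint families, so the union of all $\sigma$-discrete open subsets of $X$ is
$\sigma$-discrete. The property in (4) passes to subspaces. Removing this
union, we may thus assume that $X$ is nonempty and has no nonempty
$\sigma$-discrete open set.

Then $X$ has no isolated points, so its discrete subspaces are nowhere dense.
Conversely, let $F$ be nowhere dense, and let the open set $U$ differ from $F$
by a $\sigma$-discrete set. Then $U\pb\overline F$ is $\sigma$-discrete, hence
empty. So $U$ is empty and $F$ is $\sigma$-discrete. The meager sets are
therefore exactly the $\sigma$-discrete sets, and $X$ is good.

Take $Y\subseteq{}^\oo\lam$ from Claim 5. Its meager subsets are
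$\sigma$-discrete, and each of its subsets differs from a relatively open set
by a $\sigma$-discrete set.

We show that $\lam=\aleph_1$. The nowhere dense sets
$\{y\in Y:\xi\notin\ran(y)\}$ $(\xi<\oo_1)$ cover $Y$. So $Y$ is the union of
discrete sets $Y_i$ $(i<\oo_1)$. For $s\in{}^{<\oo}\lam$ let
\[
 Y(s)=\{y: Y_i\cap[s]=\{y\}\text{ for some }i<\oo_1\}.
\]
Then $|Y(s)|\le\aleph_1$, and each $y\in Y$ belongs to $Y(y\rest n)$ for some
$n$. If $\lam>\aleph_1$, we can choose $h(s)<\lam$ outside the ranges of all
members of $Y(s)$. Then no $y\in Y$ satisfies $(\ddagger)$, contrary to
Claim 5.

Now put $\delta(y)=\sup\{y(n)+1:n<\oo\}$ and $S=\{\delta(y):y\in Y\}$. Given a
club $C\subseteq\oo_1$, let $h(s)$ be the least element of $C$ above all terms
of $s$. If $y$ satisfies $(\ddagger)$ then
$\delta(y)=\sup_nh(y\rest n)\in C$. So $S$ is stationary.

For $\alp\in S$ choose $y_\alp\in Y$ with $\delta(y_\alp)=\alp$. All terms of
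$y_\alp$ are below $\alp$, so $(\dagger)$ holds for these sequences. Applying
it to initial segments which isolate points, we see that
$\{y_\alp:\alp\in T\}$ is not discrete when $T\subseteq S$ is stationary. Hence
it is not $\sigma$-discrete either.

Let $T\subseteq S$ be stationary. Take an open $U\subseteq{}^\oo\oo_1$ such
that $U\cap Y$ differs from $\{y_\alp:\alp\in T\}$ by a $\sigma$-discrete set.
Then $T'=\{\alp\in S:y_\alp\in U\}$ differs from $T$ by a nonstationary set. By
$(\dagger)$ there is an $s$ with $[s]\subseteq U$ such that
$\{\alp\in S:s\subseteq y_\alp\}$ is stationary. This set is included in $T'$,
hence in $T$ mod $\ns$. There are only $\aleph_1$ sequences $s$, so $(*)$
holds. Theorem 1 is proved.

\bigskip
\noindent{\bf Proof of Theorem 2.}
If (1) is consistent then, by (B), so is ${\rm ZFC}+{\rm CH}+(*)$. This theory
implies (3) by Claim 1, and (3) implies (2). By (B) again, it is enough to show
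that a model $V$ of (2) has a forcing extension with CH and a normal
$\aleph_1$-dense ideal on $\oo_1$.

By (G1) and Claim 5, there are an uncountable $\lam$ and a good dense subspace
$Y$ of ${}^\oo\lam$. The base $\{Y\cap[s]:s\in{}^{<\oo}\lam\}$, ordered by
inclusion, is isomorphic to the collapse $\col(\oo,\lam)={}^{<\oo}\lam$. So by
Claim 3 each $V$-generic $G\subseteq\col(\oo,\lam)$ gives an embedding
$j:V\to M$, with $M$ closed under $\oo$-sequences from $V[G]$. In particular
$M$ and $V[G]$ have the same reals, and
\[
 j(\oo_1^V)=\oo_1^M=\oo_1^{V[G]}=(\lam^+)^V.
\]
We want to collapse $\lam$ to $\aleph_1$ and keep this embedding. That requires
some cardinal arithmetic at $\lam$, which the space itself provides. The first
part of the next claim follows an argument of Jech and Prikry for saturated
ideals \cite{jechprikry}.

\bigskip
\noindent{\bf Claim 6.}
{\sl In $V$:}
\begin{enumerate}
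\item $2^\lam=\lam^+$.
\item {\sl $Y$ has a non-meager subset of cardinality at most $\lam$.}
\item $\lam^{\aleph_0}=\lam$.
\end{enumerate}

\bigskip
\noindent{\bf Proof.}
1. By elementarity $M$ satisfies CH, hence so does $V[G]$. As $\lam$ is
countable in $V[G]$, the set $P(\lam)^V$ has size at most
$\oo_1^{V[G]}=(\lam^+)^V$ there. The forcing preserves cardinals above $\lam$,
so $2^\lam=\lam^+$ in $V$.

2. Suppose not. By part 1 we can list the non-meager $G_\delta$ subsets of $Y$
as $\langle E_\xi:\xi<\lam^+\rangle$. Each has more than $\lam$ points, so we
can choose $a_\xi,b_\xi\in E_\xi$ recursively, all distinct. Neither
$A=\{a_\xi:\xi<\lam^+\}$ nor $Y\pb A$ includes any $E_\xi$. But one of these two
sets is non-meager, and a non-meager set with the Baire property includes a
non-meager $G_\delta$. This is a contradiction.

3. Let $Y_0\subseteq Y$ be non-meager with $|Y_0|\le\lam$. Let $a\subseteq\lam$
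be countable. Applying $(\ddagger)$ to the constant functions with values in
$a$, we find $y\in Y_0$ with $a\subseteq\ran(y)$. So $\lam$ has at most
$\lam\cdot2^{\aleph_0}=\lam$ countable subsets.

\medskip
We finish by lifting $j$ below a master condition, as is usual in
constructions of dense ideals (compare \cite{eskew}). Let $P$ be the set of
functions from countable ordinals into $\lam$, ordered by extension. By
Claim 6, $|P|=\lam$ and $|Y|\le\lam$. Let $H\subseteq P$ be generic over $V$.
As $P$ is countably closed, $V[H]$ has the same reals and the same $\oo_1$ as
$V$. In $V[H]$, CH holds and $\col(\oo,\lam)$ has size $\aleph_1$.

Let $K\subseteq\col(\oo,\lam)$ be generic over $V[H]$. In $V$, the product
$P\times\col(\oo,\lam)$ has size $\lam$ and makes $\lam$ countable. Any such
forcing is equivalent to $\col(\oo,\lam)$ \cite[Lemma 26.7]{jech}. So
$V[H][K]=V[G]$ for some $V$-generic $G\subseteq\col(\oo,\lam)$. Let $j:V\to M$
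be the embedding given by $G$, and work in $V[G]$.

By the closure of $M$, the forcing $j(P)$ is countably closed in $V[G]$. For
$p\in P$ we have $j(p)=j\circ p$. The function $p^*=j\circ\bigcup H$ has the
countable domain $\oo_1^V$, so it belongs to $M$. It is thus a condition of
$j(P)$ extending $j(p)$ for every $p\in H$.

Each subset of $j(P)$ in $M$ is represented by a function in $V$ from $Y$ to
the power set of $P$. In $V$ there are at most $(2^\lam)^\lam=\lam^+$ such
functions. So in $V[G]$ there are at most $\aleph_1$ dense subsets of $j(P)$
which belong to $M$. Using countable closure, build a decreasing sequence of
length $\oo_1^{V[G]}$ below $p^*$ which meets all of them. It generates an
$M$-generic filter $H^*\subseteq j(P)$ containing $j(p)$ for all $p\in H$.
Therefore
\[
 \tau^H\longmapsto j(\tau)^{H^*}
\]
is an elementary embedding of $V[H]$ into $M[H^*]$. It is definable in
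$V[H][K]$, and it moves $\oo_1^{V[H]}$. Since $K$ was arbitrary, Claim 4
applies in $V[H]$ with $Q=\col(\oo,\lam)$. It gives a normal $\aleph_1$-dense
ideal on $\oo_1$ there, and Theorem 2 is proved.

\bigskip
\noindent{\bf Remark.}
Suppose that a good metric space exists, with no assumption on the continuum,
and let $Y$ and $\lam$ be as in Claim 5. If $\lam=\aleph_1$, Theorem 1 applies.
If $\lam^{\aleph_0}=\lam$, add a Cohen subset of $\lam^+$. This forces
$2^\lam=\lam^+$ and adds no $\lam$-sequences, so $Y$ stays good. The argument
after Claim 6 then gives a normal $\aleph_1$-dense ideal in a further
extension. In both cases we get the consistency of infinitely many Woodin
cardinals. We have not proved this lower bound when
$\aleph_1<\lam<\lam^{\aleph_0}$, and we do not know whether that case can
occur. By Claim 6 it cannot occur under CH.

\end{document}
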